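\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Abb}{\mathbb{A}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\sfr}{\mathfrak{s}}
\newcommand{\uf}{\mathfrak{u}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\gr}{\operatorname{gr}}
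\newcommand{\MT}{\operatorname{MT}}
\newcommand{\PGaL}{\mathrm{P}\Gamma\mathrm{L}}
\newcommand{\smin}{\smallsetminus}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{theorem*}{Theorem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\title[A Deligne--Drinfeld theorem for number fields]{A Deligne--Drinfeld theorem for number fields, and unipotent fundamental groups of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a number field. We prove that the outer automorphism group of the unipotent fundamental group of the plane minus all $F$-rational lines is the motivic Galois group of mixed Tate motives over $F$, extended by the collineation group. We deduce that the unipotent fundamental group of any higher-dimensional function field over $\Qbar$ detects the mixed Tate motivic Galois group of $\Qbar$.
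\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The following statement was conjectured by Deligne and Drinfeld. One inclusion is due to Brown \cite{Bro}, and the other was proved in 2026 in \cite{OAI1}; see also \cite{Wil,Hir2}.

\begin{theorem*}
The motivic Galois group of mixed Tate motives over $\Z$ is the pro-algebraic Grothendieck--Teichm\"uller group.
\end{theorem*}

The second group is defined topologically, in terms of the unipotent fundamental group of $M_{0,5}$, which is the complement of six lines in the plane. This paper proves an analogue over \emph{every number field} $F$, in which the six lines are replaced by all the lines defined over $F$. No condition on inertia and no symmetry has to be imposed on the automorphisms.

The starting point is the birational Torelli theorem of Topaz \cite{Top}. It recovers a function field of dimension at least two from the mixed Hodge structure on $\HH^1$ and the two-step nilpotent quotient of the rational fundamental group. We show that, over $\Qbar$, the remaining nilpotent quotients recover the mixed Tate motivic Galois group as well.

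\subsection{Main results}

Let $F$ be a subfield of $\Qbar$ and $\sigma:F\hookrightarrow\Cbb$ an embedding. Write $\MT(F)$ for the Tannakian category of mixed Tate motives over $F$ \cite{DG}, $B_\sigma$ for its Betti fibre functor, and $G_\sigma(F)$ for the group of tensor automorphisms of $B_\sigma$. Thus $G_\sigma(F)$ is the group of $\Q$-points of the motivic Galois group.

For a smooth geometrically connected $F$-variety $U$, let $\mf_\sigma(U)$ be the Lie algebra of the Malcev completion of $\pi_1(U(\Cbb))$ over $\Q$. Put
\[ \pf_\sigma(F):=\varprojlim_A\ \mf_\sigma(\Pbb^2\smin A), \]
where $A$ varies over the finite unions of $F$-rational lines and the base point is generic. All homomorphisms are understood to be continuous.

\begin{maintheorem}\label{thm:A}
The natural outer action of $G_\sigma(F)$ on $\pf_\sigma(F)$ fits in a split exact sequence
\[ 1\to G_\sigma(F)\to\Out(\pf_\sigma(F))\to\PGaL_3(F)\to1. \]
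\end{maintheorem}

It follows that $G_\sigma(F)$ is the automorphism group of the functor $\mf_\sigma$ on complements of hyperplane arrangements over $F$ (Corollary~\ref{cor:IOM}). This is a unipotent form of the question of Ihara and the conjecture of Oda--Matsumoto.

For a function field $K|\Qbar$, put $\mf_\sigma(K):=\varprojlim_U\mf_\sigma(U)$, where $U$ varies over the nonempty open subsets of a smooth model. Its abelianization is dual to the generic cohomology $\HH^1(K|\Qbar,\Q)$ of \cite{Top}. An isomorphism of fields $\gamma:L\cong K$ gives an embedding $\sigma\gamma$ of $\Qbar$ and an identification $\mf_\sigma(K)=\mf_{\sigma\gamma}(L)$. A nonconstant $t\in L$ gives a surjection $t_*:\mf_\sigma(L)\to\mf_\sigma(\Qbar(T))$.

\begin{maintheorem}\label{thm:B}
Let $K$ and $L$ be function fields of transcendence degree $\ge2$ over $\Qbar$, and let $\alpha:\mf_\sigma(K)\cong\mf_\sigma(L)$ be an isomorphism which respects the mixed Hodge structures on $\HH^1$. Then there is a unique pair $(\gamma,g)$, consisting of a field isomorphism $\gamma:L\cong K$ and an isomorphism $g:B_{\sigma\gamma}\cong B_\sigma$ of fibre functors on $\MT(\Qbar)$, such that
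\[
\begin{tikzcd}
\mf_\sigma(K)=\mf_{\sigma\gamma}(L)\ar[r,"t_*"]\ar[d,"\alpha"']&\mf_{\sigma\gamma}(\Qbar(T))\ar[d,"g"]\\
\mf_\sigma(L)\ar[r,"t_*"']&\mf_\sigma(\Qbar(T))
\end{tikzcd}
\]
commutes up to an inner automorphism for every $t\in L\smin\Qbar$.

If $K$ is unirational, every pair $(\gamma,g)$ occurs. For arbitrary $K=L$, every pair $(\mathrm{id},g)$ with $g$ unipotent arises from an $\alpha$ which is trivial on $\HH^1$.
\end{maintheorem}

The Hodge condition is automatic when both fields have irregularity zero. For any $K$ as above and any nonconstant $t\in K$, the theorem gives the following characterization. An outer automorphism of the free Lie algebra $\mf_\sigma(\Qbar(T))$ lies in the unipotent radical of $G_\sigma(\Qbar)$ if and only if it lifts along $t_*$ to an automorphism of $\mf_\sigma(K)$ which is trivial on $\HH^1$. We do not determine whether an $\alpha$ with trivial $(\gamma,g)$ must be inner.

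Both theorems rest on a calculation which is valid over any infinite field $F$. Let $\gf(F)$ be the graded topological Lie algebra over $\Q$ with a generator $e_\ell$ of degree one for each line $\ell$ of $\Pbb^2(F)$, and relations
\begin{equation}\label{eq:relations}
\sum_\ell e_\ell=0,\qquad [e_\ell,e_P]=0\quad(P\in\ell),\qquad\text{where } e_P:=\sum_{\ell\ni P}e_\ell .
\end{equation}
Let $\Gcal(F)$ be the \emph{Goncharov Lie coalgebra} of Kupers--Rudenko--Sierra \cite{KRS1}, which is defined by the $E_\infty$-homology of the groups $\mathrm{GL}_n(F)$.

\begin{maintheorem}\label{thm:C}
For every infinite field $F$, the Lie algebra of outer derivations of $\gf(F)$ of positive degree is the graded dual of $\Gcal(F)$. If $F$ is a number field, it is topologically free, with space of generators $\Hom(K_{2n-1}(F),\Q)$ in each degree $n\ge1$.
\end{maintheorem}

\subsection{Earlier work}

Apart from $\Z$, a description of Grothendieck--Teichm\"uller type is known for $\Z[1/2]$, by Hirose \cite{Hir1}. We know of none for general number fields. Theorem~\ref{thm:A} concerns infinite arrangements, and it neither uses nor reproves these results about finite ones.

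For absolute Galois groups, the question of Ihara was answered by Pop \cite{Pop2}, and Pop--Topaz \cite{PT} gave a variant based on line arrangements. Ayoub \cite{Ayo} described the full motivic Galois group in terms of the local systems of geometric origin on all varieties. The Malcev completion, in contrast, depends only on the abstract fundamental group.

The pro-$\ell$ counterpart of Theorem~\ref{thm:B} is Bogomolov's program \cite{Bog,BT,Pop1}, completed in \cite{OAI2}. There, in the abelian-by-central setting, only field isomorphisms and scalars occur.

\subsection{A comment about the proof}

Three earlier results are combined here:
\begin{enumerate}
\item The presentation of $\Gcal(F)$, and its identification with the motivic Lie coalgebra when $F$ is a number field, both due to Kupers--Rudenko--Sierra \cite{KRS1,KRS2}. This is the deep arithmetic input (Facts~\ref{fact:KRS1} and~\ref{fact:KRS2}).
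\item The motivic fundamental groups of Deligne--Goncharov \cite{DG}, and Goncharov's motivic correlators \cite{Gon}.
\item The anabelian theorem of Topaz \cite{Top}, which produces $\gamma$ in Theorem~\ref{thm:B}.
\end{enumerate}
There are three new steps. The first is a \emph{local theory}, proved in the appendix, which shows that every derivation of $\gf(F)$ of positive degree preserves inertia up to conjugacy. The second shows that the relations of \cite{KRS1} are exactly the conditions for a derivation to extend from the line to the plane (\S\ref{sec:anab}). Here the use of a fibration follows the work of Drinfeld \cite{Dri} and Ihara \cite{Iha} on braid Lie algebras. The third shows that the quotient of $\mf_\sigma(K)$ defined by a dominant map to the plane is determined by its effect on $\HH^1$ (\S\ref{sec:ff}).

\section{Special derivations}\label{sec:special}

The homogeneous pieces of our graded Lie algebras are \emph{linearly compact}, i.e.\ inverse limits of finite-dimensional $\Q$-vector spaces. Linear maps between such spaces are assumed continuous. They have closed image, and an inverse limit of nonempty closed affine subspaces is nonempty. A hat denotes the product of the homogeneous pieces.

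\subsection{Cyclic functions}

For a set $I$, let $\ff(I)$ be the inverse limit of the free Lie algebras on $(e_i)_{i\in J}$, for $J\subset I$ finite. For any $J\subset I$, put $e_J:=\sum_{i\in J}e_i$. We identify $p\in\ff(I)_n$ with the function $p(i_1,\dots,i_n)$ giving the coefficient of the word $e_{i_1}\cdots e_{i_n}$. The functions which arise are those satisfying the shuffle relations \cite{Reu}. The centralizer of a nonzero element of degree one is the line which it spans.

A derivation $D$ of $\ff(I)$ of degree $n\ge1$ is \emph{special} if $De_I=0$ and $De_i=[e_i,p_i]$ with $p_i\in\ff(I)_n$, for all $i$. The element $p_i$ is unique once we require $p_i(i)=0$ when $n=1$. Put
\[ \varphi(i_0,\dots,i_n):=p_{i_0}(i_1,\dots,i_n). \]
The condition $\sum_i[e_i,p_i]=0$ says that $\varphi$ is invariant under cyclic permutations. Hence special derivations $D=D_\varphi$ correspond bijectively to \emph{cyclic functions} of degree $n$. These are the cyclically invariant functions $\varphi:I^{n+1}\to\Q$ which vanish on constant tuples and satisfy the shuffle relations in the last $n$ variables. This description goes back to Drinfeld \cite{Dri}; see also \cite{Gon}. We write $\sfr(I)$ for the graded Lie algebra of cyclic functions.

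If $De_i=[e_i,p_i]$ and $D'e_i=[e_i,q_i]$, then
\begin{equation}\label{eq:bracket}
[D,D']e_i=\big[e_i,\ Dq_i-D'p_i+[p_i,q_i]\big].
\end{equation}
Reading off coefficients, one finds that the bracket of $\sfr(I)$ is dual to
\begin{equation}\label{eq:cobracket}
(i_0,\dots,i_n)\mapsto\sum_{j=0}^n\sum_{k=1}^{n-1}(i_j,\dots,i_{j+k})\wedge(i_j,i_{j+k+1},\dots,i_{j+n}),
\end{equation}
with indices modulo $n+1$. In particular, pullback along any map $J\to I$ is a homomorphism $\sfr(I)\to\sfr(J)$.

For a two-element subset $b$ of $I$, let $T_b\in\sfr(I)_1$ be the function which is $1$ on the two orderings of $b$ and $0$ elsewhere.

\begin{lemma}\label{lem:star}
Let $J$ be finite, $*\notin J$, and $p\in\ff(J)_n$. Let $p(T)\in\sfr(J\cup\{*\})$ be obtained by substituting $T_{\{*,j\}}$ for $e_j$. Then $p(T)(*,j_1,\dots,j_n)=p(j_1,\dots,j_n)$ for all $j_k\in J$.
\end{lemma}
\begin{proof}
The derivations in question take values in the ideal generated by $e_*$. Modulo this ideal, the element $Dq_*-D'p_*+[p_*,q_*]$ in \eqref{eq:bracket} is therefore $[p_*,q_*]$.
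\end{proof}

\subsection{Admissible functions}\label{subsec:admissible}

Let $E_n$ be the set of two-element subsets of $\{0,\dots,n\}$. Substituting $T_b$ for $e_b$ and evaluating at $(0,1,\dots,n)$ defines a linear form on $\ff(E_n)_n$. Write it as
\[ p\mapsto\sum_{w\in(E_n)^n}s_w\,p(w),\qquad s_w\in\Q. \]
The combination $\sum s_ww$ is well defined modulo shuffle products.

Let $F$ be a field and $x,y\in F^{n+1}$. For $b=\{i,j\}$ with $y_i\ne y_j$, put $z_b:=(x_i-x_j)/(y_i-y_j)$. For $w=(b_1,\dots,b_n)$, put $z_w:=(z_{b_1},\dots,z_{b_n})$. In sums over $w$ we omit the terms for which $z_w$ is undefined.

We call $\varphi\in\sfr(F)_n$ \emph{admissible} if it is invariant under simultaneous translation of its arguments, and
\begin{equation}\label{eq:decomp}
\varphi(x)-\varphi(y)=\sum_ws_w\,\varphi(0,z_w)
\end{equation}
for all nonconstant $x,y\in F^{n+1}$. The right-hand side depends only on the class of $\sum s_ww$ modulo shuffles, since $w\mapsto\varphi(0,z_w)$ is an element of $\ff(E_n)_n$. Let $\af(F)\subset\sfr(F)$ be the graded space of admissible functions. For $n=1$, taking $x=y$ shows that $\varphi(0,1)=0$.

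\section{The Lie algebra of a projective plane}\label{sec:plane}

In this section and the next, $F$ is an infinite field, and points and lines are those of $\Pbb^2(F)$. For a finite set $A$ of lines, let $\gf_A$ be the Lie algebra defined by \eqref{eq:relations} and $e_\ell=0$ for $\ell\notin A$. By definition, $\gf=\gf(F)$ is the degreewise inverse limit of the $\gf_A$.

\subsection{Projection from a point}\label{subsec:proj}

Fix a point $O$. Choose coordinates in which the lines through $O$ are the vertical lines $t=a$, for $a\in F$, and the line at infinity. Denote the corresponding generators by $e_a$ and $e_\infty$. The other lines form a set $N$. They are the graphs of the functions $\ell(t)=x-yt$, and we put $\ell(\infty):=y$. For $a\in F\cup\{\infty\}$ we then have a surjection $\ev_a:N\to F$, $\ell\mapsto\ell(a)$. Note that
\[ e_O=e_F+e_\infty=-e_N. \]

Define a homomorphism $\rho:\ff(F)\to\sfr(N)$ as follows: $\rho(e_a)(\ell,\ell')$ is $1$ if $\ell\ne\ell'$ and $\ell(a)=\ell'(a)$, and is $0$ otherwise. As a derivation, $\rho(e_a)$ sends $e_\ell$ to $[e_\ell,\sum_{\ell'(a)=\ell(a)}e_{\ell'}]$. For a tuple $\boldsymbol\ell=x-yt\in N^{n+1}$, the pullback of $\rho(e_a)$ to $\{0,\dots,n\}$ is $\sum_{z_b=a}T_b$. Therefore
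\begin{equation}\label{eq:rho}
\rho(p)(\boldsymbol\ell)=\sum_ws_w\,p(z_w)\qquad(p\in\ff(F)_n).
\end{equation}

The next lemma is the familiar structure of a fibre-type arrangement (cf.\ \cite{FR}).

\begin{lemma}\label{lem:semidirect}
One has $\gf=\ff(N)\rtimes_\rho\ff(F)$.
\end{lemma}
\begin{proof}
Let $J\subset N$ be finite, and let $S\subset F$ be a finite set containing every $a\in F$ at which two members of $J$ agree. The sets $A=J\cup S\cup\{\infty\}$ are cofinal. Eliminate $e_\infty$ from the presentation of $\gf_A$. The relations $[e_\ell,e_P]=0$, for $\ell\in J$ and $P$ affine, are those of $\ff(J)\rtimes\ff(S)$.

The other relations follow from the identities $\sum_{\ell\ni P}[e_\ell,e_P]=0$ and $\sum_{P\in\ell}[e_\ell,e_P]=0$. The first gives the remaining relation at each affine point. The second then gives the relation at the point at infinity of each affine line. Finally, the first gives the relations involving $e_\infty$.
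\end{proof}

Write $\nf_O:=\ff(N)$, and let $\pr_O:\gf\to\gf/\nf_O\cong\ff(F)$ be the projection.

\subsection{Centralizers}

Let $\df_P$ and $\df_\ell$ be the centralizers of $e_P$ and $e_\ell$ in $\gf$. They play the role of decomposition groups.

\begin{lemma}\label{lem:centralizers}
The following hold.
\begin{enumerate}
\item One has $\df_O=\Q e_O\oplus\ff(F)$. In particular, $\df_O$ is topologically generated by the $e_\ell$ with $\ell\ni O$.
\item The algebra $\df_\ell$ is topologically generated by $e_\ell$ and the $e_P$ with $P\in\ell$. If $O\notin\ell$, then $\pr_O|_{\df_\ell}$ is surjective with kernel $\Q e_\ell$. If $\ell$ is the line through $O$ indexed by $a\in F\cup\{\infty\}$, then $\df_\ell=\Q e_a\oplus\ev_a^*\ff(F)$.
\item Distinct lines $\ell,\ell'$ meeting at $P$ satisfy $\df_\ell\cap\df_{\ell'}=\Q e_P$. In particular, $\gf$ has trivial centre.
\end{enumerate}
\end{lemma}
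\begin{proof}
The subalgebra $\ff(F)$ commutes with $e_O$, and the centralizer of $e_O$ in the free Lie algebra $\nf_O$ is $\Q e_O$. This gives (1).

If $O\notin\ell$, the closed subalgebra described in (2) commutes with $e_\ell$ and maps onto $\gf/\nf_O$, while the centralizer of $e_\ell$ in $\nf_O$ is $\Q e_\ell$. This gives the first two assertions of (2). The third restates the first.

For (3), take $O=P$, and let the two lines be indexed by $a,a'\in F$. The intersection is $\ev_a^*\ff(F)\cap\ev_{a'}^*\ff(F)$. Since $(\ev_a,\ev_{a'}):N\to F^2$ is bijective, a homogeneous element of this intersection is a constant function on words. A nonzero constant satisfies the shuffle relations only in degree one.
\end{proof}

\subsection{Collineations}

The continuous dual $V$ of $\gf_1$ is the space of finitely supported functions on lines with sum zero. Let $V_P\subset V$ consist of those supported on the lines through $P$. The following argument uses isotropic subspaces, as in the theory of resonance varieties \cite{LY}.

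\begin{proposition}\label{prop:graded}
The group of graded automorphisms of $\gf$ is $\Q^\times\times\PGaL_3(F)$.
\end{proposition}
\begin{proof}
Call a subspace $W\subset V$ \emph{isotropic} if $u\wedge u'$ annihilates the quadratic relations for all $u,u'\in W$. This means that
\[ u(e_\ell)\,u'(e_P)=u'(e_\ell)\,u(e_P)\qquad\text{whenever }P\in\ell. \]
Each $V_P$ is isotropic, and $V_P\cap V_Q=0$ for $P\ne Q$. We claim that every isotropic $W$ of infinite dimension lies in some $V_P$.

Let $0\neq u\in W$ have support $A$, and let $\Sigma$ be the finite set of intersection points of lines of $A$. The elements of $W$ which vanish on $A$ form a subspace $W'$ of finite codimension. If $\ell'$ is in the support of an element of $W'$, then $u(e_P)=0$ for all $P\in\ell'$. Hence $\ell'$ meets the lines of $A$ only in $\Sigma$. There are infinitely many such $\ell'$, so one of them contains just one point $P$ of $\Sigma$. Then all lines of $A$ pass through $P$, so $\Sigma=\{P\}$, and every $\ell'$ passes through $P$. Thus $V_P$ contains $u$ and $W'$. As $W'$ has finite codimension, $P$ does not depend on $u$. This proves the claim.

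A graded automorphism therefore permutes the $V_P$. For distinct points $P,Q,R$, the space $V_P\cap(V_Q+V_R)$ is spanned by the difference $[PQ]-[PR]$ of two lines. It vanishes exactly when the points are collinear. So the permutation is a collineation, and it comes from $\PGaL_3(F)$ by the fundamental theorem of projective geometry. If it is trivial, then every $[\ell]-[\ell']$ is an eigenvector. The linear relation between the differences of three lines shows that the eigenvalues agree.
\end{proof}

\section{An anabelian result}\label{sec:anab}

We keep the notation of \S\ref{subsec:proj}. This section is independent of the theory of motives.

\begin{theorem}\label{thm:anab}
Every derivation of $\gf$ of positive degree preserves $\nf_O$. Passing to $\gf/\nf_O=\ff(F)$ is injective on outer derivations of positive degree. The image consists of the classes of the $D_\varphi$ with $\varphi\in\af(F)$. This identifies the Lie algebra of outer derivations of positive degree with $\af(F)$, which is a subalgebra of $\sfr(F)$.
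\end{theorem}

\subsection{Normalized derivations}

We need the following consequence of the local theory in the appendix.

\begin{lemma}\label{lem:flags}
Let $D$ be a derivation of $\gf$ of positive degree, and let $P\in\ell$.
\begin{enumerate}
\item One has $De_P\in[e_P,\gf]$.
\item If $De_P=0$, then $De_\ell\in[e_\ell,\df_P]$.
\item If $De_\ell=0$, then $De_P\in[e_P,\df_\ell]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assertion (1) is Theorem~\ref{thm:local}. For (2), let $Q\ne P$ be a point of $\ell$, and choose $u$ such that $D+\ad u$ kills $e_Q$. This derivation preserves $\df_Q$, which contains $e_\ell$. Since $\pr_P(\df_Q)$ lies in degree one, we get $\pr_P(De_\ell)=\pr_P[e_\ell,u]$. Choose $d\in\df_P$ with $\pr_Pd=\pr_Pu$. Both $De_\ell$ and $[e_\ell,d]$ lie in $\df_P$, on which $\pr_P$ is injective in degrees $\ge2$. Hence they are equal.

For (3), write $De_P=[e_P,u]$, and choose $Q\notin\ell$ and $d\in\df_\ell$ with $\pr_Qd=\pr_Qu$. Both $De_P$ and $[e_P,d]$ lie in $\df_\ell$, and we conclude in the same way.
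\end{proof}

Let $D$ have degree $n\ge1$. By (1) and (2), after adding an inner derivation we may assume that $De_O=De_\infty=0$. By (2) again, $D$ restricts to a special derivation $D_\varphi$ of $\ff(F)$; write $De_a=[e_a,p_a]$ as in \S\ref{sec:special}. For $\ell\in N$ we have $De_\ell\in[e_\ell,\gf]=[e_\ell,\nf_O]$, because $\gf=\nf_O+\df_\ell$. So $D$ also restricts to a special derivation $D_\Phi$ of $\ff(N)$. Let $\psi\in\sfr(F)$ be the restriction of $\Phi$ to the constant functions in $N$.

The inner derivations which kill $e_O$ and $e_\infty$ are spanned by $\ad e_O$ and $\ad e_F$. Adding the first changes $(\varphi(0,1),\psi(0,1))$ by $(0,1)$, and adding the second changes it by $(-1,0)$. Call $D$ \emph{normalized} if it kills $e_O$ and $e_\infty$ and, in case $n=1$, satisfies $\varphi(0,1)=\psi(0,1)=0$. Then every outer derivation of positive degree has a unique normalized representative, and the normalized derivations form a Lie algebra.

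\subsection{Restriction to a fibre}

Let $D$ be normalized, and put $p_\infty:=0$.

\begin{lemma}\label{lem:fibre}
For each $a\in F\cup\{\infty\}$ there is a cyclic function $\psi_a$ on $F$ such that
\begin{equation}\label{eq:fibre}
\Phi(\boldsymbol\ell)+\rho(p_a)(\boldsymbol\ell)=\psi_a(\boldsymbol\ell(a))
\end{equation}
for all $\boldsymbol\ell\in N^{n+1}$ for which the tuple $\boldsymbol\ell(a)$ is nonconstant.
\end{lemma}
\begin{proof}
The derivation $D_a:=D+\ad p_a$ kills $e_O$ and $e_a$. Its restriction to $\ff(N)$ corresponds to $\Phi+\rho(p_a)$. Put $N_c:=\ev_a^{-1}(c)$ for $c\in F$. The points $P\neq O$ of the line indexed by $a$ correspond to the elements $c\in F$, with $e_P=e_a+e_{N_c}$.

By Lemmas~\ref{lem:flags}(3) and~\ref{lem:centralizers}(2), we have $D_ae_{N_c}=[e_{N_c},r_c]$ with $r_c\in\ev_a^*\ff(F)$. Thus $D_a$ restricts to a special derivation of $\ev_a^*\ff(F)\cong\ff(F)$. Let $\psi_a$ be its cyclic function.

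Now $D_a+\ad r_c$ kills $e_P$, and $\df_P=\Q e_P\oplus\ff(N_c)$. Lemma~\ref{lem:flags}(2) gives
\[ D_ae_\ell=[e_\ell,r_c+d_\ell],\qquad d_\ell\in\ff(N_c),\qquad\text{for }\ell\in N_c. \]
The element $d_\ell$ vanishes on every word which has a letter outside $N_c$. This proves \eqref{eq:fibre}.
\end{proof}

\begin{proposition}\label{prop:necessary}
The function $\varphi$ is admissible, and it determines $D$.
\end{proposition}
\begin{proof}
We apply \eqref{eq:fibre} and \eqref{eq:rho} to several kinds of tuples. On tuples of constant functions $\rho(p_a)$ vanishes. Hence $\psi_a=\psi$ for all $a\in F$.

Next take $\boldsymbol\ell=(t,c_1,\dots,c_n)$, with $c_i$ constant. By Lemma~\ref{lem:star}, $\rho(p_a)(\boldsymbol\ell)=\varphi(a,c_1,\dots,c_n)$. So, on nonconstant tuples, $\psi-\varphi$ does not depend on its first argument. By cyclic symmetry the same holds for each argument. As $F$ is infinite, $\psi-\varphi$ takes a single value on nonconstant tuples. This value is zero, by the shuffle relations if $n\ge2$ and by the normalization if $n=1$. Thus, for $a\in F$,
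\begin{equation}\label{eq:master}
\varphi(x-ay)=\Phi(x-yt)+\sum_ws_w\,\varphi(a,z_w)\qquad\text{if $x-ay$ is nonconstant.}
\end{equation}

If $y$ is constant, the sum is empty, so $\varphi$ is translation invariant. If $y$ is nonconstant, then $\Phi(x-yt)=\psi_\infty(y)$ for all $x$. Take $x=0$ and $a=-1$. The sum in \eqref{eq:master} is then a multiple of $\varphi(-1,0,\dots,0)$. This vanishes by the shuffle relations if $n\ge2$, and it equals $\varphi(0,1)=0$ if $n=1$. Hence $\psi_\infty=\varphi$. Now \eqref{eq:master} with $a=0$ is \eqref{eq:decomp}.

Finally, a nonconstant tuple of lines has a nonconstant value at some $a\in F$. So \eqref{eq:master} determines $\Phi$ from $\varphi$.
\end{proof}

\subsection{Concluding the proof}

It remains to show that every admissible $\varphi$ comes from a normalized derivation. Write $D_\varphi e_a=[e_a,p_a]$, and define
\[ \Phi(x-yt):=\begin{cases}\varphi(y)&\text{if $y$ is nonconstant,}\\ \varphi(x)&\text{if $y$ is constant.}\end{cases} \]
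This is a cyclic function on $N$, since the two cases are stable under permutations.

Fix $a\in F$, and put $\Phi_a:=\Phi+\rho(p_a)$. We have $\Phi_a(x-yt)=\varphi(x-ay)$ whenever $x-ay$ is nonconstant. For constant $y$ this is translation invariance. For nonconstant $y$ it follows from \eqref{eq:rho}, translation invariance, and \eqref{eq:decomp} for the pair $(x-ay,y)$.

Thus $\Phi_a-\ev_a^*\varphi$ is a cyclic function supported on tuples contained in a single $N_c$. So the derivation $\Delta:=D_{\Phi_a}$ satisfies $\Delta e_\ell=[e_\ell,r_c+d_\ell]$ for $\ell\in N_c$, where
\[ r_c\in\ev_a^*\ff(F),\qquad d_\ell\in\ff(N_c),\qquad\sum_{\ell\in N_c}[e_\ell,d_\ell]=0. \]
The derivation $\tau:=\rho(e_a)$ kills $\ev_a^*\ff(F)$, and it acts on $\ff(N_c)$ by $u\mapsto[u,e_{N_c}]$. Hence
\[ \Delta e_{N_c}-\tau(r_c+d_\ell)+[r_c+d_\ell,e_{N_c}]=[e_{N_c},r_c]-[d_\ell,e_{N_c}]+[r_c+d_\ell,e_{N_c}]=0. \]
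By \eqref{eq:bracket}, $[\Delta,\tau]=0$. This says that $[D_\Phi,\rho(e_a)]=\rho(D_\varphi e_a)$. As this holds for every $a$, the pair $(D_\Phi,D_\varphi)$ is a derivation of $\ff(N)\rtimes\ff(F)$, and it is normalized.

Finally, a special derivation of $\ff(F)$ is inner only if it is a multiple of $\ad e_F$. The condition $\varphi(0,1)=0$ in degree one therefore shows that $\af(F)$ injects into the outer derivations of $\ff(F)$. This proves Theorem~\ref{thm:anab}.\qed

\begin{corollary}\label{cor:out}
One has $\Out(\widehat\gf)=\exp(\widehat\af(F))\rtimes(\Q^\times\times\PGaL_3(F))$. The subgroup $\exp(\widehat\af(F))\rtimes\Q^\times$ embeds in $\Out(\widehat\ff(F))$ through $\pr_O$.
\end{corollary}
\begin{proof}
An automorphism of $\widehat\gf$ preserves the closed lower central series. It is therefore uniquely the product of a graded automorphism and an automorphism which is trivial on $\gf_1$. The logarithm of the latter is a series of derivations of positive degree. Apply Proposition~\ref{prop:graded} and Theorem~\ref{thm:anab}.
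\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\subsection{Motivic fundamental groups}\label{subsec:motivic}

Let $F\subset\Qbar$. If $F$ has infinite degree, $\MT(F)$ is the colimit of the categories attached to its number fields. We recall the following from \cite[\S\S1--4]{DG}.

The category $\MT(F)$ has a canonical graded fibre functor $\omega$, with group $\mathbb G_m\ltimes\exp(\widehat\uf)$. For a number field, the graded Lie algebra $\uf=\uf(F)$ is topologically free on $\Hom(K_{2n-1}(F),\Q)$ in degree $n\geq1$. Every fibre functor over $\Q$ is isomorphic to $\omega$.

The unipotent fundamental groupoid of a hyperplane complement over $F$ is functorially the realization of a groupoid in $\MT(F)$. For punctured lines one may use tangential base points. If $F=\Qbar$, the same holds for all smooth unirational varieties. In these cases the weight filtration is the lower central series. So the $\omega$-realization of the Lie algebra of $\Pbb^2\smin A$ is $\widehat\gf_A$, by Kohno's presentation \cite{Koh}.

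We pass to limits as follows. Consider two inverse sequences of pro-nilpotent Lie algebras with surjective transition maps. Suppose we are given levelwise isomorphisms which are compatible up to inner automorphisms. Correcting them one level at a time gives an isomorphism of the limits. This isomorphism is unique up to an inner automorphism: if an automorphism is inner at each level, then the logarithms of the conjugating elements form an inverse system of nonempty closed affine subspaces. The same reasoning applies to derivations.

All our systems of open sets are countable. So an isomorphism of fibre functors induces an outer isomorphism of the corresponding limits, independently of base points. This defines the actions in Theorems~\ref{thm:A} and~\ref{thm:B}. A choice of isomorphism $B_\sigma\cong\omega$ gives compatible identifications
\[ \pf_\sigma(F)=\widehat\gf(F),\qquad G_\sigma(F)=\exp(\widehat\uf)\rtimes\Q^\times. \]
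Here $\Q^\times$ acts through the grading. By Theorem~\ref{thm:anab}, $\uf$ acts through a graded homomorphism
\[ \mu:\uf(F)\to\af(F). \]

\subsection{Correlators}

With the standard tangential base point at infinity, the $\omega$-realization of the Lie algebra of $\Abb^1\smin S$ is $\widehat\ff(S)$. Local monodromy is motivic, so $u\in\uf_n$ acts by a special derivation. Letting $S$ grow gives a cyclic function $\varphi_u$ on $F$. Goncharov's \emph{motivic correlator} \cite[\S10]{Gon} is the linear form $u\mapsto\varphi_u(x_0,\dots,x_n)$, up to a conventional sign depending only on $n$. For $u\in\uf_1=\Hom(F^\times,\Q)$, one has $\varphi_u(x_0,x_1)=\pm u(x_0-x_1)$.

Projection from $O$ is a morphism of varieties. Hence $\mu(u)$ and $\varphi_u$ define the same outer derivation of $\ff(F)$. In degree one both vanish at $(0,1)$. It follows that
\begin{equation}\label{eq:mu}
\mu(u)=\varphi_u .
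\end{equation}

We state the theorems of Kupers--Rudenko--Sierra in dual form. They use an explicit signed sum $\sum_ws'_ww$ of words $w\in(E_n)^n$, which is independent of the field.

\begin{fact}[{\cite[Theorems C.a and C.b]{KRS1}}]\label{fact:KRS1}
For any field $F$, the dual of $\Gcal_n(F)$ is the space of translation invariant cyclic functions of degree $n$ on $F$ which satisfy \eqref{eq:decomp} with $s'_w$ in place of $s_w$. The generators indexed by tuples with distinct entries span $\Gcal_n(F)$, and on them the cobracket is \eqref{eq:cobracket}.
\end{fact}

\begin{fact}[{\cite[Theorem D.a]{KRS1}, \cite[Theorem A]{KRS2}}]\label{fact:KRS2}
For a number field $F$, sending the generators of $\Gcal(F)$ to the motivic correlators gives an isomorphism onto the motivic Lie coalgebra. Equivalently, $u\mapsto\varphi_u$ is a bijection from $\uf(F)_n$ onto the space described in Fact~\ref{fact:KRS1}.
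\end{fact}

Fact~\ref{fact:KRS2} extends to all $F\subset\Qbar$ by passing to the limit. It is noted in \cite{KRS1} that $\sum s'_ww$ has the form of the symbol of a correlator. The next lemma makes the comparison with $\sum s_ww$ independent of conventions.

\begin{lemma}\label{lem:symbol}
The sums $\sum s_ww$ and $\sum s'_ww$ agree modulo shuffles. Hence $\af(F)$ is the graded dual of $\Gcal(F)$, as a Lie algebra, for every infinite field $F$.
\end{lemma}
\begin{proof}
Put $c_w:=s_w-s'_w$, and work over $\Q$. By \eqref{eq:mu} and Fact~\ref{fact:KRS2}, every $\varphi_u$ satisfies both versions of \eqref{eq:decomp}. Take $y_i=2^i$ and $x_i=4^i$, so that the integers $z_{\{i,j\}}=2^i+2^j$ are distinct. Choose distinct primes $q_b$, for $b\in E_n$, larger than all these integers. Choose an integer $a$ with $a\equiv z_b+q_b\pmod{q_b^2}$ for all $b$. The two relations for the pair $(x-ay,y)$ give
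\[ \sum_wc_w\,\varphi_u(a,z_w)=0\qquad(u\in\uf(\Q)_n). \]
Let $u_b\in\uf(\Q)_1$ be the $q_b$-adic valuation, with the appropriate sign. On the set formed by $a$ and all the $z_{b'}$, the function $\varphi_{u_b}$ restricts to $T_{\{a,z_b\}}$. For $p\in\ff(E_n)_n$, take $u=p((u_b)_b)$. Lemma~\ref{lem:star} gives $\sum_wc_wp(w)=0$. This is the first assertion. The second follows from Fact~\ref{fact:KRS1}.
\end{proof}

\subsection{Concluding the proof}

By Lemma~\ref{lem:symbol}, Fact~\ref{fact:KRS2} and \eqref{eq:mu}, the map $\mu:\uf(F)\to\af(F)$ is an isomorphism for every $F\subset\Qbar$. Theorem~\ref{thm:A} now follows from Corollary~\ref{cor:out}. Theorem~\ref{thm:C} follows from Theorem~\ref{thm:anab}, Lemma~\ref{lem:symbol}, and the structure of $\uf(F)$ recalled above.\qed

\begin{corollary}\label{cor:IOM}
Let $\mathcal V$ be the category of complements of finite unions of $F$-rational hyperplanes in projective spaces over $F\subset\Qbar$. Regard $\mf_\sigma$ as a functor from $\mathcal V$ to Lie algebras with homomorphisms modulo inner automorphisms. Then its automorphism group is $G_\sigma(F)$. For $F=\Qbar$, the same holds for the category of smooth unirational varieties.
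\end{corollary}
\begin{proof}
The group $G_\sigma(F)$ acts on the functor by \S\ref{subsec:motivic}. Conversely, an automorphism $\theta$ of the functor gives an outer automorphism of $\pf_\sigma(F)$. It preserves $\HH^1(\Pbb^2\smin A)$ for every $A$, so its collineation is trivial. By Theorem~\ref{thm:A}, it comes from a unique element of $G_\sigma(F)$. Dividing by this element, we may assume that $\theta$ is trivial on every $\Pbb^2\smin A$. By projection it is then trivial on every $\Pbb^1\smin S$.

Every $U\in\mathcal V$ receives a morphism from some $\Pbb^1\smin S$ which is surjective on $\HH_1(-,\Q)$, hence on $\mf_\sigma$. Indeed, take a general line, composed in the unirational case with a dominant rational map from a projective space. So $\theta$ is trivial on $U$.
\end{proof}

\section{Function fields}\label{sec:ff}

In this section $\gf=\gf(\Qbar)$. Fix a function field $K|\Qbar$ and a complex embedding $\sigma$ of $\Qbar$. We trivialize Tate twists, and write $\HH^i(K)$ for generic cohomology with rational coefficients. Put $H:=\HH^1(K)$, so that the abelianization of $\mf_\sigma(K)$ is the dual $H^\vee$. The Kummer map $\kappa:(K^\times/\Qbar^\times)\otimes\Q\to H$ is injective \cite[\S6]{Top}.

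\subsection{Commuting pairs}

The kernel of the cup-product $\bigwedge^2H\to\HH^2(K)$ is dual to $\gr^2\mf_\sigma(K)$, the second quotient of the closed lower central series; this follows from \cite{Sul} by passing to the limit. We say that $a,b\in H^\vee$ \emph{commute} if the form $a\wedge b$ factors through the cup-product. Equivalently, their bracket vanishes in $\gr^2\mf_\sigma(K)$.

Let $v$ be a divisorial valuation of $K$, with uniformizer $\varpi$, residue field $Kv$, and residue map $\partial_v\in H^\vee$. For $\eta\in H$, let $s_v\eta\in\HH^1(Kv)$ be the specialization of the unramified class $\eta-\partial_v(\eta)\kappa(\varpi)$. By \cite[Fact 2.2]{Top},
\[ \partial_v(\eta\cup\eta')=\partial_v(\eta)\,s_v\eta'-\partial_v(\eta')\,s_v\eta. \]
Hence $\partial_v$ commutes with $\lambda\circ s_v$ for every $\lambda\in\HH^1(Kv)^\vee$.

\subsection{Maps to the plane}

Two algebraically independent elements of $K$ generate a subfield $K_0$, and define a dominant rational map $f$ to $\Pbb^2$. We have inclusions $V\subset\HH^1(K_0)\subset H$, and thus a surjection $f_1:H^\vee\to\gf_1$.

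\begin{proposition}\label{prop:descent}
Let $m\ge2$, and let $c:H^\vee\to\gf_m$ be a linear map such that
\begin{equation}\label{eq:cocycle}
[c(a),f_1b]+[f_1a,c(b)]=0
\end{equation}
whenever $a$ and $b$ commute. Then $c=D\circ f_1$ for a derivation $D$ of $\gf$ of degree $m-1$.
\end{proposition}
\begin{proof}
Let $E\subset H$ be the image of the transpose of $c$. Thus $c(a)=0$ if and only if $a|_E=0$. The main point is to show that $E\subset V$.

\smallskip\noindent\emph{Step 1. If the centre $C$ of a divisorial valuation $v$ on $\Pbb^2$ is neither a point nor a line, then $\partial_v|_E=0$.}

In this case $f_1\partial_v=0$. By \eqref{eq:cocycle}, $c(\partial_v)$ commutes with the space $M\subset\gf_1$ of linear forms on $V$ which factor through $\HH^1(Kv)$. These are the forms which factor through $(\Qbar(C)^\times/\Qbar^\times)\otimes\Q$. If $C=\Pbb^2$, then $M=\gf_1$, and $c(\partial_v)=0$ because the centre of $\gf$ is trivial.

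Otherwise $C$ is a curve of degree $\ge2$. Choose $O\notin C$. Projection from $O$ is nonconstant on $C$, so $M$ maps onto $(\gf/\nf_O)_1$. Hence $\pr_Oc(\partial_v)$ is central, and $c(\partial_v)\in\nf_O$. A general line through $O$ meets $C$ transversally in two distinct smooth points $P,P'$. The form $\operatorname{ord}_P-\operatorname{ord}_{P'}$ on $\Qbar(C)^\times$ vanishes on $V_O$ but not on $V$. It gives a nonzero element of $M\cap\nf_O$. Since $\nf_O$ is free and $m\ge2$, we get $c(\partial_v)=0$.

\smallskip\noindent\emph{Step 2. Choice of a model.}

Choose a smooth model $U$ and an open $W\subset\Abb^2$ such that $f:U\to W$ is smooth, surjective, and a topological fibre bundle \cite[Corollaire 5.1]{Ver}. By Zariski's theorem, there is a dense open set $\Lcal$ of lines $\ell$ for which $\pi_1(\ell\cap W)\to\pi_1(W)$ is surjective. For $\ell\in\Lcal$, the smooth divisor $Y=f^{-1}(\ell)$ is connected, hence irreducible, and $f_1\partial_Y=e_\ell$. We use an affine equation of $\ell$ as uniformizer, so that $s_Y(V)\subset\HH^1(\Qbar(\ell))$. By \eqref{eq:cocycle},
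\begin{equation}\label{eq:line}
f_1(\lambda\circ s_Y)=0\quad\Longrightarrow\quad c(\lambda\circ s_Y)\in\df_\ell .
\end{equation}
By Lemma~\ref{lem:centralizers}(3), an element of $\gf_m$ which lies in $\df_\ell$ for two lines $\ell$ is zero.

\smallskip\noindent\emph{Step 3. One has $E\subset V+\HH^1(U)$.}

By Step 1, a class $\eta\in E$ has residues on $U$ only along components of inverse images of lines. Let $P\in W$, and let $Z$ be a component of $f^{-1}(P)$. For each line $\ell'\ni P$, exactly one component $Y'$ of $f^{-1}(\ell')$ contains $Z$. Let $a_Z\in H^\vee$ be the sum of these $\partial_{Y'}$. Then $f_1a_Z=e_P$.

Suppose that $P\in\ell\in\Lcal$, and put $Y=f^{-1}(\ell)$. Subtracting from $\eta$ a combination of Kummer classes of lines through $P$ gives a class which extends over the generic point of $Z$. Distinct lines are transversal and $f$ is smooth, so
\[ a_Z=\partial_Y+\partial_Z\circ s_Y\qquad\text{on }E+V, \]
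where $\partial_Z$ is the residue along the divisor $Z$ of $Y$. If $Z'$ is another component of $f^{-1}(P)$, then \eqref{eq:line} with $\lambda=\partial_Z-\partial_{Z'}$ gives $c(a_Z-a_{Z'})\in\df_\ell$. All but finitely many points $P$ lie on two lines of $\Lcal$. For those points, $a_Z=a_{Z'}$ on $E$.

Now fix $\eta\in E$, a line $\ell'$ meeting $W$, and two components $Y_1,Y_2$ of $f^{-1}(\ell')$. Both surject onto $\ell'\cap W$. Choose $P\in\ell'\cap W$ outside the finite exceptional set, and on no other line above which $\eta$ has a residue. Taking $Z\subset Y_1$ and $Z'\subset Y_2$ gives $\partial_{Y_1}\eta=\partial_{Y_2}\eta$. So we can subtract an element of $V$ from $\eta$ to remove all its residues on $U$. The result lies in $\HH^1(U)$.

\smallskip\noindent\emph{Step 4. One has $E\subset V$.}

Let $\ell\in\Lcal$ and $Y=f^{-1}(\ell)$. We claim that a class $\eta\in V+\HH^1(U)$ with $s_Y\eta\in\HH^1(\Qbar(\ell))$ lies in $\HH^1(K_0)$. We may assume that $\eta\in\HH^1(U)$, so that $\eta|_Y=f^*\eta_0$. Comparing residues shows that $\eta_0\in\HH^1(\ell\cap W)$.

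View $\eta$ and $\eta_0$ as homomorphisms on fundamental groups. The class $\eta$ vanishes on the fibres of $f$ over $\ell$, so it factors through the image $\Gamma$ of $\pi_1(U)$ in $\pi_1(W)$. The image of $\pi_1(Y)$ in $\pi_1(\ell\cap W)$ is the inverse image of $\Gamma$. Hence $\eta_0$ kills the kernel of the surjection $\pi_1(\ell\cap W)\to\pi_1(W)$. It therefore descends to $W$, and $\eta$ is the pullback of the resulting class. This proves the claim.

Let $a\in H^\vee$ vanish on $\HH^1(K_0)$. By the claim, $a$ agrees on $V+\HH^1(U)$ with $\lambda\circ s_Y$, for some $\lambda$ vanishing on $\HH^1(\Qbar(\ell))$. Step 3 and \eqref{eq:line} give $c(a)\in\df_\ell$. This holds for all $\ell\in\Lcal$, so $c(a)=0$. Thus $E\subset\HH^1(K_0)$. The valuation of any plane curve extends to a divisorial valuation of $K$. By Step 1, the classes in $E$ therefore have residues on $\Pbb^2$ only along lines. This means that $E\subset V$.

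\smallskip\noindent\emph{Step 5. Conclusion.}

We now have $c=D\circ f_1$ for a linear map $D:\gf_1\to\gf_m$. Let $P\in\ell$, and let $v$ be a divisorial valuation of $K$ with centre $\ell$. Then $f_1\partial_v$ is a nonzero multiple of $e_\ell$. Extend the residue at $P$ from $\HH^1(\Qbar(\ell))$ to a linear form $\lambda$ on $\HH^1(Kv)$. Then $f_1(\lambda\circ s_v)\in e_P+\Q e_\ell$. So \eqref{eq:cocycle} gives $[De_\ell,e_P]+[e_\ell,De_P]=0$. Hence $D$ respects \eqref{eq:relations}, and extends to a derivation.
\end{proof}

\begin{theorem}\label{thm:rigid}
Let $h,h':\mf_\sigma(K)\to\widehat\gf$ be homomorphisms which both induce $f_1$ on abelianizations. Then $h=\theta\circ h'$ for an automorphism $\theta$ of $\widehat\gf$ which is trivial on $\gf_1$.
\end{theorem}
\begin{proof}
Suppose that $h$ and $h'$ agree in degrees $<m$, where $m\geq2$. We have
\[ (h-h')[a,b]=[(h-h')a,hb]+[h'a,(h-h')b]. \]
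So $h-h'$ sends the $j$-th term of the lower central series into degrees $\ge m+j-1$. Its component of degree $m$ is therefore a map $c:H^\vee\to\gf_m$. The component of degree $m+1$ of the displayed identity gives \eqref{eq:cocycle}. With $D$ as in Proposition~\ref{prop:descent}, the maps $h$ and $\exp(D)\circ h'$ agree in degrees $\le m$. Iterating, and taking the convergent product of these exponentials, gives $\theta$.
\end{proof}

\subsection{Concluding the proof}

We now prove Theorem~\ref{thm:B}. The map $\alpha^*:\HH^1(L)\to\HH^1(K)$ respects mixed Hodge structures and the kernel of the cup-product. By \cite[Theorem 5.1 and \S6]{Top}, there are a unique field isomorphism $\gamma:L\cong K$ and a unique $\varepsilon\in\Q^\times$ such that $\alpha^*\kappa(t)=\varepsilon\,\kappa(\gamma t)$ for all $t\in L^\times$. The diagrams in the theorem force such an identity, so $\gamma$ is the only possible choice.

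Choose an isomorphism $g_0:B_{\sigma\gamma}\cong B_\sigma$. After rescaling by the grading, we may assume that the diagrams for $(\gamma,g_0)$ commute on abelianizations. Let $t,t'\in L$ be algebraically independent, and let $f=(t,t')$ be the corresponding map to the plane. Then
\[ f_*\circ\alpha,\quad g_0\circ f_*\ :\ \mf_{\sigma\gamma}(L)\longrightarrow\pf_\sigma(\Qbar)\cong\widehat\gf \]
induce the same nonzero multiple of $f_1$ on abelianizations. Apply Theorem~\ref{thm:rigid} to $L$ and $\sigma\gamma$, after rescaling $\widehat\gf$, and then apply Theorem~\ref{thm:A}. We obtain $g_f:B_{\sigma\gamma}\cong B_\sigma$ such that $f_*\circ\alpha=g_f\circ f_*$ up to an inner automorphism.

Projecting to the two coordinates shows that $g_f$ makes the diagrams for $t$ and $t'$ commute. The map $t_*$ is surjective, and $G_\sigma(\Qbar)$ embeds in $\Out(\mf_\sigma(\Qbar(T)))$ by Corollary~\ref{cor:out} and the bijectivity of $\mu$. So $g_f$ is determined by $t$ alone, and also by $t'$ alone. Any two nonconstant elements of $L$ are algebraically independent of a common third element. Hence $g:=g_f$ does not depend on $f$. This proves existence and uniqueness.

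If $K$ is unirational, then any pair $(\gamma,g)$ induces an isomorphism $\alpha$ by \S\ref{subsec:motivic}, and the diagrams commute by functoriality.

Finally, let $K$ be arbitrary. The unipotent fundamental groupoids of smooth $\Qbar$-varieties are functorially systems of realizations; see \cite{Woj} and \cite[\S3]{DG}. Let $G'$ be the Tannaka group of the category of such systems at the Betti functor. The realization functor on $\MT(\Qbar)$ is fully faithful, and its image is stable under subobjects \cite[2.14]{DG}. So $G'$ surjects onto the motivic Galois group. By strictness of weights, the pro-unipotent subgroup $W_{-2}G'$ surjects onto the unipotent radical. Passing to Lie algebras shows that it does so on $\Q$-points.

Lift a unipotent $g$ to $W_{-2}G'(\Q)$. The lift acts trivially on $\HH^1(U)$ for each smooth $U$, since the weights there are $1$ and $2$. The limit procedure of \S\ref{subsec:motivic} gives the required automorphism $\alpha$. This completes the proof of Theorem~\ref{thm:B}.\qed

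\appendix
\section{The local theory}

The local theory of \cite{Top} identifies inertia in the abelianization. Here we need to control inertia up to conjugacy in the whole Lie algebra. Let $F$ be an infinite field and $\gf=\gf(F)$.

\begin{theorem}\label{thm:local}
For every derivation $D$ of $\gf$ of positive degree and every point $O$, one has $De_O\in[e_O,\gf]$.
\end{theorem}

\subsection{A criterion for commutators}

\begin{lemma}\label{lem:commutator}
Let $J$ be a finite set, and $R$ the free associative algebra on $(e_j)_{j\in J}$. Let $0\ne x\in\ff(J)_1$, and let $m\in\ff(J)$ be homogeneous of degree $\ge2$. If $m\in xR+Rx$, then $m\in[x,\ff(J)]$.
\end{lemma}
\begin{proof}
Complete $x$ to a basis $x,y_1,\dots,y_r$ of $\ff(J)_1$. No pure power of $x$ occurs in $m$. For each nonempty word $y_{i_1}\cdots y_{i_k}$, identify
\[ x^{n_0}y_{i_1}x^{n_1}\cdots y_{i_k}x^{n_k}\quad\text{with}\quad X_0^{n_0}\cdots X_k^{n_k}. \]
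Let $Q\in\Q[X_0,\dots,X_k]$ be the corresponding component of $m$.

The derivation of $R$ given by $x\mapsto1$ and $y_i\mapsto0$ kills Lie elements of degree $\ge2$. Hence $Q$ is invariant under simultaneous translation of the variables. By hypothesis, $Q$ vanishes where $X_0=X_k=0$. It therefore vanishes where $X_0=X_k$, so it is divisible by $X_0-X_k$.

Multiplication by $X_0-X_k$ corresponds to $\ad x$. Thus $m=[x,r]$ for some $r\in R$. The Poincar\'e--Birkhoff--Witt theorem gives a projection $R\to\ff(J)$ which commutes with $\ad x$. Applying it proves the lemma.
\end{proof}

\subsection{Concluding the proof}

We use the notation of \S\ref{subsec:proj}. Put $m:=De_O$, which has degree $\ge2$. Applying $D$ to $[e_a,e_O]=0$ gives
\[ [e_a,m]\in[e_O,\gf]=[e_N,\ff(N)]\qquad(a\in F). \]
So $\pr_Om$ is central in $\ff(F)$, and hence $m\in\ff(N)$. By linear compactness, it suffices to prove the following for each nonempty finite $J\subset N$: the image $m_0$ of $m$ in $\ff(J)$ lies in $[e_J,\ff(J)]$.

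Since $F$ is infinite, there is a line $*\in N$ which is parallel to no member of $J$, and which contains no intersection point of two members of $J$. For $j\in J$, let $a_j\in F$ be the abscissa of the point where $j$ meets $*$. On the quotient $\ff(J\cup\{*\})$, the element $e_{a_j}$ acts by the derivation
\[ \tau_j:\quad e_j\mapsto[e_j,e_*],\qquad e_*\mapsto[e_*,e_j],\qquad e_i\mapsto0\quad(i\in J\smin\{j\}). \]
If $m'$ is the image of $m$ in this quotient, then
\begin{equation}\label{eq:generic}
\tau_jm'=[e_J+e_*,u_j]
\end{equation}
for some $u_j$ of degree $\ge2$. Setting $e_*=0$ shows that the part of $u_j$ not involving $e_*$ commutes with $e_J$. That part is therefore zero.

Let $R$ be as in Lemma~\ref{lem:commutator}, and write $m_0=\sum_{j\in J}r_je_j$ with $r_j\in R$. We compare the words in which $e_*$ occurs exactly once, as the last letter. Let $re_*$, with $r\in R$, be the corresponding part of $m'$. On the left of \eqref{eq:generic} these words contribute $(r_j-r)e_je_*$. On the right they contribute an element of $e_JRe_*$. Hence $(r_j-r)e_j\in e_JR$ for every $j$. Summing over $j$ gives
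\[ m_0-re_J\in e_JR. \]
By Lemma~\ref{lem:commutator}, $m_0\in[e_J,\ff(J)]$. This proves Theorem~\ref{thm:local}.\qed

\end{document}
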